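\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SSS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\SH}{\op{SH}}
\newcommand{\Syn}{\op{Syn}}
\newcommand{\Spc}{\op{Spc}}
\newcommand{\Th}{\op{Th}}
\newcommand{\Be}{\op{Be}}
\newcommand{\fib}{\op{fib}}
\newcommand{\cofib}{\op{cofib}}
\newcommand{\MU}{\op{MU}}
\newcommand{\MGL}{\op{MGL}}
\newcommand{\id}{\op{id}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
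\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Synthetic localisations of the Morel--Voevodsky category]{On the synthetic localisations of the Morel--Voevodsky category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\subset\C$ be algebraically closed. To every complex orientable ring spectrum $E$ we attach a $\wedge$-projector in the whole stable $\A^1$-homotopy category $\SH(k)$, and we compute the local category which it cuts out: after completion at any prime, it is the category of split $E$-synthetic spectra. In particular, $\F_p$-synthetic spectra, which encode the classical Adams spectral sequence, and their analogues for all Morava K-theories are smashing localisations of $p$-complete motivic spectra. The points of positive characteristic of the Balmer spectra of these categories inject into $\Spc(\SH^c(k))$, and none of them is isotropic. The proof rests on an h-principle: with finite coefficients, topological maps become algebraic, and topological relations hold algebraically, on a topologically split cover.
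\end{abstract}

\maketitle

\section{Introduction}

The Balmer spectrum of a tensor triangulated category \cite{Ba1} organises its objects geometrically. As in commutative algebra, one wants to know both the points of this space and the local categories which live near them. For finite spectra the points were found by Hopkins and Smith \cite{HS}, and they correspond to the Morava K-theories $K(p,m)$.

For the compact part $\SH^c(k)$ of the Morel--Voevodsky category \cite{MV} much less is known. Balmer \cite{Ba2} and Heller--Ormsby \cite{HO} compared its spectrum with those of the Grothendieck--Witt and Milnor--Witt rings. Du and Vishik \cite{DV} used $\wedge$-projectors annihilating anisotropic varieties to build local versions of $\SH(k)$, and obtained from them the \emph{isotropic points} $\mathfrak a_{(p,m),L}$, indexed by Morava K-theories and by classes of field extensions $L/k$. These points reflect the arithmetic of $k$. If $k$ is algebraically closed, there is only one for each $(p,m)$ \cite[Example 8.9]{DV}.

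For such fields, on the other hand, the \emph{cellular} subcategory has a topological description. Gheorghe--Wang--Xu \cite{GWX} showed that over $\C$ its $p$-completion is a deformation governed by the Adams--Novikov spectral sequence. Pstr\k{a}gowski \cite{Ps} built a category of \emph{$E$-synthetic spectra}, which plays the same role for the $E$-based Adams spectral sequence, and identified the $p$-complete cellular category with that of even $\MU$-synthetic spectra. Haine and Pstr\k{a}gowski \cite{HP} extended this comparison to a realisation functor on all of $\SH(\C)$. This leaves two questions. How close is such a realisation to an equivalence beyond cellular objects? And are the other Adams spectral sequences, starting with the classical one, motivic too?

In this article we answer both. For a ring spectrum $E$, let $\Syn(E)$ be the category of \emph{split $E$-synthetic spectra}: the stable category generated by symbols $\nu F$, for finite spectra $F$, in which the cofibre sequences split by $E$ remain cofibre sequences (Definition \ref{def-syn}). For $E=K(p,m)$, $1\leq m\leq\infty$, where $K(p,\infty)=\op H\F_p$, it is exactly Pstr\k{a}gowski's category. We call $E$ complex orientable if its unit factors through $\MU$. Then there is a tensor functor
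$$
R_E:\SH(k)\longrightarrow\Syn(E)
$$
which sends a smooth projective variety $X$ to $\nu(X(\C)_+)$. A prime ideal has \emph{characteristic $p$} if it does not contain $\one/p$. Our main result is the following.

\begin{theorem}\label{main}
Let $k\subset\C$ be algebraically closed and let $E$ be complex orientable.
\begin{itemize}
\item[$(1)$] The right adjoint of $R_E$ is fully faithful on torsion objects.
\item[$(2)$] There is a $\wedge$-projector $\Upsilon_E\in\SH(k)$ such that, for every prime $p$, the functor $R_E$ induces a tensor equivalence
$$
(\Upsilon_E\wedge\SH(k))^\wedge_p\simeq\Syn(E)^\wedge_p.
$$
\item[$(3)$] The map $\Spc(\Syn(E)^c)\to\Spc(\SH^c(k))$ is injective on points of positive characteristic. None of the resulting points is isotropic.
\end{itemize}
\end{theorem}

Thus, with no cellularity assumption, we obtain local versions of $\SH(k)$ which are completely known in terms of topology. Their $p$-completions do not depend on $k$. The theorem also has consequences for algebraic cycles. For instance, every even-degree complex cobordism class of a smooth projective variety, whatever its Hodge type, becomes algebraic modulo $p^m$ under an algebraic correspondence which is split injective on cobordism (Corollary \ref{cycles}). The rational analogue of part $(1)$ is false (Remark \ref{rational}).

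The proof compares two additive categories: the \emph{pure} motivic spectra, built from Thom spectra of smooth proper varieties, and the finite spectra. Call a map in $\SH(k)$ a \emph{cover} if its Betti realisation is a split epimorphism. The essential statement is that, modulo $p^m$, every finite limit of pure objects is covered by a pure object. We first cover such a limit by a smooth affine variety. For this we represent stable maps by morphisms of varieties, using Asok--Hoyois--Wendt \cite{AHW}, and replace topological homotopies by algebraic ones, using Gromov's composed sprays \cite{Gr}. We then pass to a projective variety by extracting roots of high order along the boundary and taking a linear section, in the manner of Godeaux--Serre. Together with Levine's comparison theorem \cite{Le}, this gives parts $(1)$ and $(2)$. Part $(3)$ requires a further argument, since compact synthetic spectra are a priori only retracts of realisations of compact objects. We remove the unwanted summands by idempotents of symmetric groups.

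We do not determine the whole of $\Spc(\SH^c(k))$. We also leave open whether the localisation in $(2)$ is finite, and whether the injection in $(3)$ is a homeomorphism onto its image.

Section \ref{s-pure} sets up pure objects and synthetic categories, and states the results which we quote. Section \ref{s-models} treats affine models of Thom spaces and the algebraisation of homotopies. Covers by smooth varieties are constructed in Section \ref{s-dom}, and covers by projective ones in Section \ref{s-proj}. Parts $(1)$ and $(2)$ of the Main Theorem are proved in Section \ref{s-main}, and part $(3)$ in Section \ref{s-points}.

\section{Pure motivic spectra and synthetic categories}\label{s-pure}

Throughout, $k\subset\C$ is algebraically closed, and categories of spectra are stable $\infty$-categories. We write $[-,-]$ for homotopy classes, $T=\A^1/\G_m$, and $\Be:\SH(k)\to\op{Sp}$ for the Betti realisation. We usually omit $\Sigma^\infty$. The letter $F$ always denotes a finite spectrum. An object $X$ is \emph{torsion} if $X\otimes\Q=0$, and \emph{$p$-torsion} if $X[1/p]=0$. A torsion object is a sum of $p$-torsion ones. By Morel \cite{Mo}, $[\one,\one]=\op{GW}(k)=\Z$, so the degree of a self-map of a motivic sphere is that of its realisation.

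Let $\cA\subset\SH(k)$ be the smallest full subcategory closed under extensions and retracts which contains the Thom spectra $\Th(X,\xi)$, for $X$ smooth and proper and $\xi\in K_0(X)$. Its objects are called \emph{pure} (``perfect pure'' in \cite{HP}). They are compact and dualisable, and $\cA$ is closed under $\wedge$ and duals. Let $\cB$ be the category of finite spectra.

For $\mathcal C=\cA$ or $\cB$, let $\cP(\mathcal C)$ be the category of additive presheaves of spectra on $\mathcal C$, with Day convolution. It is generated by the compact objects $y(N)=\tau_{\geq0}\op{map}(-,N)$. The inclusions of $\cA$ and $\cB$ extend to colimit-preserving tensor functors $|-|:\cP(\cA)\to\SH(k)$ and $|-|:\cP(\cB)\to\op{Sp}$.

\begin{theorem}[{\cite[\S1.3]{HP}, \cite[Proposition 3.6]{BKWX}}]\label{HP}
\leavevmode
\begin{itemize}
\item[$(1)$] For pure $N$ and $N'$ we have $[N,\Sigma N'\wedge\MGL]=0$.
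\item[$(2)$] The right adjoint $X\mapsto\op{map}(-,X)$ of $|-|$ identifies $\SH(k)$ with the full subcategory of $\cP(\cA)$ of presheaves which send cofibre sequences of pure objects to fibre sequences.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem 3]{Le}}]\label{Levine}
If $A\in\SH(k)$ is compact and effective, then $\Be:[\one,A/n]\to\pi_0(\Be(A)/n)$ is bijective for every $n\geq1$.
\end{theorem}

A cofibre sequence $F'\to F\to F''$ of finite spectra is \emph{$E$-split} if the composite $F''\to\Sigma F'\to\Sigma F'\wedge E$ is zero.

\begin{definition}\label{def-syn}
$\Syn(E)\subset\cP(\cB)$ is the full subcategory of presheaves which send $E$-split cofibre sequences to fibre sequences.
\end{definition}

This is the right orthogonal of the total cofibres of $y(F')\to y(F)\to y(F'')$ for $E$-split sequences. These are compact and generate a tensor ideal. So the left adjoint $L_E:\cP(\cB)\to\Syn(E)$ is a finite tensor localisation, and the objects $\nu F=L_Ey(F)$ are compact dualisable generators. If $E=K(p,m)$, then every $E_*F$ is projective, and a sequence is $E$-split exactly when $E_*F\to E_*F''$ is onto. In this case $\Syn(E)$ is the category of $E$-synthetic spectra, by \cite[Theorem 2.8]{Ps}.

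The functor $f=\Be:\cA\to\cB$ gives an adjoint pair
$$
f_!:\cP(\cA)\rightleftarrows\cP(\cB):f^*,
$$
where $f^*$ is restriction and $f_!$ is the tensor functor with $f_!y(N)=y(\Be N)$. By Theorem \ref{HP}(1), $f$ takes cofibre sequences of pure objects to $\MU$-split ones. Hence, for complex orientable $E$, the functor $f^*$ restricts to
$$
G_E:\Syn(E)\longrightarrow\SH(k).
$$
Consequently $L_Ef_!$ factors through the localisation $|-|$. This defines the tensor functor $R_E$, left adjoint to $G_E$, with $R_E(N)=\nu(\Be N)$ for pure $N$. It is a strongly monoidal variant of the realisation of \cite[\S1.6]{HP}. It preserves compact objects, so $G_E$ preserves colimits and satisfies the projection formula.

\section{Affine models of Thom spaces}\label{s-models}

By a \emph{geometric map} we mean a morphism of Nisnevich sheaves on $k$-schemes of finite type. Such maps can be composed and smashed, and they restrict to maps of motivic spaces. By Voevodsky's lemma \cite[\S3]{GP}, a geometric map $X\to Y/(Y\setminus W)$ is given by a closed subset $Z\subset X$, an \'etale neighbourhood $X'$ of $Z$, and a morphism $X'\to Y$ under which the preimage of $W$ is $Z$.

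If $W\subset Y$ is a closed embedding of smooth affine varieties with normal bundle $\mathcal N$, the purity equivalence $Y/(Y\setminus W)\simeq\Th(\mathcal N)$ is induced by an isomorphism of sheaves. For $Y=\A^n$, embed $\mathcal N$ in $T_{\A^n}|_W$ as a complement of $T_W$; then $(w,v)\mapsto w+v$ is \'etale along the zero section. For general $Y\subset\A^n$, compose this map with the \'etale-local retraction of $\A^n$ onto $Y$ given by the first case.

The following models are pull-backs of the quadrics of \cite{ADF}. The argument for part $(3)$ is that of Kaliman--Zaidenberg \cite{KZ}.

\begin{lemma}\label{model}
Let $\cE$ be a vector bundle on a smooth affine $W$. For every $s\gg0$ there are a pointed smooth affine variety $H$ and a pointed geometric map $c:H\to T^s\wedge\Th(\cE)$ such that:
\begin{itemize}
\item[$(1)$] $c$ is a stable equivalence and $H(\C)$ is $(2s-1)$-connected;
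\item[$(2)$] every geometric map $X\to T^s\wedge\Th(\cE)$ from an affine scheme of finite type is $\A^1$-homotopic to one which lifts to a morphism $X\to H$;
\item[$(3)$] there are finitely many $\G_a$-actions on $H$ whose vector fields span the tangent space at every point.
\end{itemize}
We call $H$ a model of $T^s\wedge\Th(\cE)$.
\end{lemma}

\begin{proof}
Choose $\cE'$ such that $\cE\oplus\cE'\oplus T_W$ is trivial of constant rank, and replace $W$ by the total space of $\cE'$. The zero section and the projection show that this is harmless. For $s\gg0$ there is now an embedding $W\subset\A^n$ with normal bundle $\cE\oplus\cO^s$, so that $T^s\wedge\Th(\cE)\cong\A^n/(\A^n\setminus W)$. We can take generators $f_1,\ldots,f_r$ of its ideal in which $f_1,f_2$ are coordinates not occurring in the other $f_i$. Put
$$
H=\Big\{(a,v,z)\in\A^n\times\A^r\times\A^1\ :\ \sum f_i(a)v_i=z(1-z)\Big\},
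$$
pointed at $(0,0,1)$. It is smooth over $\A^n$. It is covered by the open sets $H_0=H\setminus\{f=0,z=1\}$ and $H_1=H\setminus\{f=0,z=0\}$. Let $c$ be $a$ on $H_0$ and the base point on $H_1$.

$(1)$ Each $H_\epsilon\to\A^n$ is a Zariski locally trivial $\A^r$-bundle over $W$ and over its complement. By the localisation theorem it is a stable equivalence over $\A^n$. So, stably, $H\simeq H/H_1=H_0/(H_0\cap H_1)\simeq\A^n/(\A^n\setminus W)$. The dense open set $(f_1,f_2)\neq0$ is an affine bundle over $(\A^2\setminus0)\times\A^{*}$. Hence $H(\C)$ is simply connected, and the Hurewicz theorem gives its connectivity.

$(2)$ Let the map be given by $Z$, $X'$ and $a':X'\to\A^n$. Give $Z$ the scheme structure of $a'^{-1}(W)$, with ideal $I\subset\cO(X)$. Choose $a:X\to\A^n$ congruent to $a'$ modulo $I^2$. The functions $f_i((1-\lambda)a'+\lambda a)$ generate $I$ modulo $I^2$, and so generate $I$ near $Z\times\A^1$. This gives a homotopy replacing $a'$ by $a$. For $J=(f_i(a))$ we have $I=J+I^2$, so $(1-z)I\subset J$ for some $z\in I$. Writing $z(1-z)=\sum f_i(a)v_i$ gives the lift.

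$(3)$ The variety $H$ has the form $\{uv=g(w)\}$, with $w$ in an affine space and $g$ non-constant. For every vector $e$ there is the action
$$
(u,v,w)\longmapsto\Big(u,\ v+\frac{g(w+\lambda ue)-g(w)}{u},\ w+\lambda ue\Big),
$$
and a similar one with $u$ and $v$ exchanged. Where $uv\neq0$ and $dg\neq0$, their vector fields span the two distinct hyperplanes $du=0$ and $dv=0$. These actions move every point into that locus. This is clear if $u\neq0$ or $v\neq0$. If $u=v=0$, then $dg\neq0$ by smoothness, and one of the actions makes $v$ non-zero. So the conjugates of these actions, in the group they generate, span every tangent space. Finitely many suffice by quasi-compactness.
\end{proof}

The next lemma is Gromov's method of composed sprays \cite{Gr}.

\begin{lemma}\label{spray}
Let $H$ be a model, $K$ a compact space, and $h_0,h_1:K\to H(\C)$ maps which are homotopic relative to a subspace $K_0$. Then there are a morphism $\omega:H\times\A^N\to H$ with $\omega(-,0)=\id$, and a continuous $\varphi:K\to\C^N$ vanishing on $K_0$, such that $\omega(h_0,\varphi)=h_1$. The derivative of $\omega$ along $\A^N$ is surjective on $H\times0$ and on the image of $(h_0,\varphi)$.
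\end{lemma}

\begin{proof}
Let $\omega_1$ be the composition of the actions in Lemma \ref{model}(3). Its derivative in the parameters is surjective at $0$. Apply the inverse function theorem on the orthogonal complement of the kernel of this derivative. We get a continuous $\psi$, defined near the diagonal of $H(\C)^2$ and zero on it, with $\omega_1(h,\psi(h,h'))=h'$ and with surjective derivative at these points. Subdivide the homotopy finely, apply $\psi$ to each step, and let $\omega$ be the corresponding iterate of $\omega_1$.
\end{proof}

We need algebraic spheres which are doubles of discs in every dimension. Put $b_0=1$, $b_{j+1}=r_{j+1}(r_{j+1}-b_j)\in k[r_1,\ldots,r_{j+1}]$, and
$$
\SSS^{j}=\{b_{j+1}=0\}\subset\A^{j+1},\qquad \SSS^{-1}=\emptyset.
$$
The scheme $\SSS^j$ consists of two copies of $\A^j$ glued along $\SSS^{j-1}$. A connected smooth variety mapping to $\SSS^j$ lands in one of the copies. So the same gluing describes $\SSS^j$ as a sheaf on smooth varieties, and it is a homotopy pushout. Thus $\SSS^j$ is equivalent to the simplicial sphere $S^j$, and its realisation is $\SSS^j(\C)$. A geometric map $x:U\times\SSS^j\to\Th(\cE)$ therefore defines a stable map
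$$
\bar x:U_+\longrightarrow\Sigma^{-j}\Th(\cE),
$$
by restriction to the summand $U_+\wedge\fib(\SSS^j_+\to\one)$.

\begin{proposition}\label{key}
Let $U$ and $W$ be smooth and affine, $\cE$ a vector bundle on $W$, $j\geq0$, and $x:U\times\SSS^j\to\Th(\cE)$ a geometric map. Suppose that $t:F\to\Be(U_+)$ satisfies $\Be(\bar x)t=0$. Then there are a smooth affine $V$ and a geometric map $V\to T^{n}\wedge U_+$ such that the induced map $g:T^{-n}\wedge V_+\to U_+$ satisfies $\bar xg=0$, and $t$ factors through $\Be(g)$.
\end{proposition}

\begin{proof}
We use induction on $j$. For $s\gg0$, take models $P$ of $T^s\wedge U_+$ and $H$ of $T^s\wedge\Th(\cE)$. By Lemma \ref{model}(2), the map $P\times\SSS^j\to T^s\wedge\Th(\cE)$ induced by $x$ lifts, up to homotopy, to a morphism $h:P\times\SSS^j\to H$. This is a pair of morphisms $h_0,h_1:P\times\A^j\to H$ which agree on $P\times\SSS^{j-1}$.

Write $\Sigma^{2s}F=\Sigma^\infty K$, where $K$ is a finite complex and $\dim K-2s$ is bounded independently of $s$. For large $s$, maps from $K$ to $P(\C)$ and from $K\times S^j$ to $H(\C)$ are in the stable range. So $\Sigma^{2s}t$ comes from a map $\kappa:K\to P(\C)$. The composite $K\times\SSS^j(\C)\to H(\C)$ vanishes stably on the summand $\Sigma^jK_+=\Sigma^jK\oplus S^j$. Indeed, it vanishes on the first term by hypothesis, and on the second by connectivity. Hence it is homotopic to a map which factors through $K$.

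Fix an equivalence of pairs $(D^j,\partial D^j)\to(\C^j,\SSS^{j-1}(\C))$. We conclude that the two maps $K\times D^j\to H(\C)$ defined by $h_0,h_1$ are homotopic relative to $K\times\partial D^j$. Apply Lemma \ref{spray}, and let
$$
V'\subset\{(u,r,\varphi)\in P\times\A^j\times\A^N\ :\ \omega(h_0(u,r),\varphi)=h_1(u,r)\}
$$
be the open subscheme where the derivative in $\varphi$ is surjective. It is smooth. Setting $\varphi=0$ gives a morphism $x':P\times\SSS^{j-1}\to V'$, and the resulting map $K\times\partial D^j\to V'(\C)$ extends to $K\times D^j$, over $P(\C)\times\C^j$. On $V'$ the maps $h_0$ and $h_1$ are joined by the $\A^1$-homotopy $\omega(h_0,\lambda\varphi)$, which is stationary along $x'$. Replace $V'$ by an affine Jouanolou device over it. The morphism $x'$ lifts, as its source is affine.

If $j=0$, take $V=V'$ and the geometric map $V'\to P\to T^s\wedge U_+$.

Let $j\geq1$, and let $t'$ be the composite $\Sigma^\infty K\to\Sigma^\infty K_+\to\Be(P_+)$. The extension over $K\times D^j$ shows that $\Be(\bar x')t'=0$. By induction there is a geometric $g':T^{-n'}\wedge V_+\to P_+$ with $\bar x'g'=0$, through whose realisation $t'$ factors. It suffices to show that $\bar hg'=0$.

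The map $\bar h$ is the difference of $h_0$ and $h_1$ on $(P\times\A^j)/(P\times\SSS^{j-1})=\Sigma^jP_+$. By the stationary homotopy, it vanishes on the cofibre of $(P\times\SSS^{j-1})_+\to V'_+$. Hence it factors through the map
$$
\Sigma^jP_+\longrightarrow\cofib(V'_+\to P_+)=\Sigma\fib(V'_+\to P_+)
$$
induced by $x'$. Since $j\geq1$, a point of $\SSS^{j-1}$ gives a section of $V'\to P$. So $\fib(V'_+\to P_+)$ is a summand of $V'_+$, and $\bar h$ factors through $\bar x'$.
\end{proof}

\begin{lemma}\label{represent}
Let $U$ be smooth and affine, $i\geq0$, and $x:U_+\to\Sigma^{-i}T^n$ a stable map. For $s\gg0$ and a model $P$ of $T^s\wedge U_+$, the induced map $P_+\to\Sigma^{-i}T^{n+s}$ is $\pm\bar h$ for a morphism $h:P\times\SSS^j\to Q$. Here $Q$ is a pointed smooth affine quadric with $\Sigma^{-j}Q\simeq\Sigma^{-i}T^{n+s}$, regarded stably as a summand of $Q_+$.
\end{lemma}

\begin{proof}
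Put $N=n+s$. If $i=0$, take $j=0$ and $Q=Q_{2N}\simeq T^N$ \cite{ADF}. If $i>0$, take $j=i-1$ and $Q=\op{SL}_N/\op{SL}_{N-1}$. By compactness, for large $s$ our map comes from an unstable map $S^j\wedge P_+\to Q$. Both quadrics are $\A^1$-naive \cite[\S4.2]{AHW}, that is, such maps are classified by $\pi_j$ of the simplicial set $Q(P\times\Delta^\bullet)$. For $j=0$ we get a morphism $P\to Q$, which we pair with the constant one.

Let $j>0$. The orbit of the base point under the simplicial group $\op{SL}_N(P\times\Delta^\bullet)$ is a Kan complex. It consists of the simplices whose associated stably free module is free. By Lindel's theorem \cite{Li} this can be checked at a vertex, so the orbit is a union of components. Our class is therefore represented by a morphism $P\times\Delta^j\to Q$ which is constant on $P\times\partial\Delta^j$.

Let $\square=\A^j$ have coordinates $l_a$, put $d_a=l_a(l_a-1)$, and let $\partial\square=\{d_1\cdots d_j=0\}$. Pull back along the degree one map $(l_1,l_1l_2,\ldots,l_1\cdots l_j)$ from the cube to the simplex. We get a representative $h':P\times\square\to Q$ which is constant on $P\times\partial\square$.

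Define $\rho_j:(\square,\partial\square)\to(\A^j,\SSS^{j-1})$ by $r_a=b_{a-1}l_a$, so that $b_a=b_{a-1}^2d_a$. It maps the face $l_j=0$ to one half of $\SSS^{j-1}$ by $\rho_{j-1}$, and all other faces to the other half. By induction it has degree $\pm1$. It is dominant, so we regard $k[r]$ as a subring of $k[l]$. Consider the maps $\theta=(\theta_1(l_1),\ldots,\theta_j(l_j))$ with $\theta_a(0)=0$ and $\theta_a(1)=1$. They are homotopic to the identity of $(\square,\partial\square)$.

We claim that, for every finite-dimensional $\Lambda\subset(d_1\cdots d_j)$ and every $M$, some $\theta$ satisfies $\theta^*\Lambda\subset b_j^Mk[r]$. We may assume $\Lambda=\Lambda'\otimes\Lambda''$, with $\Lambda'\subset d_1\cdots d_{j-1}k[l_1,\ldots,l_{j-1}]$ and $\Lambda''\subset d_jk[l_j]$. Choose $\theta_j$ constant to high order at $0$ and $1$, so that $\theta_j^*\Lambda''\subset d_j^Mk[l_j]_{\leq e}$ for some degree bound $e$. By induction, choose the other $\theta_a$ so that they send $\Lambda'$ into $b_{j-1}^{2M+e}k[r_1,\ldots,r_{j-1}]$. The claim follows.

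Thus $h'\theta=h_0\rho_j$ for some $\theta$ and some morphism $h_0:P\times\A^j\to Q$ constant on $P\times\SSS^{j-1}$. Pair $h_0$ with the constant morphism to get $h$.
\end{proof}

\section{Covers by smooth varieties}\label{s-dom}

An \emph{affine spectrum} is an object $T^n\wedge V_+$, with $n\in\Z$ and $V$ smooth and affine. A map from it to a $T$-suspension or desuspension of a Thom space is called geometric if it is a $T$-twist of a geometric map. Recall that a map $g$ is a \emph{cover} if $\Be(g)$ is a split epimorphism. Covers are stable under composition, base change, sums and $\wedge$.

\begin{definition}
An object of $\SH(k)$ is \emph{dominated} if it has a cover by an affine spectrum. A compact object $B$ is \emph{tame} if, for every map $x:M\to B$ from an affine spectrum, there is a cover $M'\to\fib(x)$ by an affine spectrum. It is \emph{strictly tame} if, moreover, the composite $M'\to M$ can be taken geometric.
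\end{definition}

By Lemma \ref{model} and the Jouanolou--Thomason trick, every Thom spectrum of a virtual bundle on a smooth variety has geometric covers $T^{-n}\wedge H_+$ for all $n\gg0$. In particular, any two affine spectra can be covered geometrically by ones with the same twist. So dominated objects are closed under finite sums, $\wedge$ and retracts.

\begin{lemma}\label{formal}
\leavevmode
\begin{itemize}
\item[$(1)$] If $A$ is dominated and $B$ is tame, then the fibre of any map $A\to B$ is dominated.
\item[$(2)$] Tame objects and strictly tame objects are closed under extensions and retracts.
\item[$(3)$] Let $B$ be compact, with $\Sigma^{-1}B$ dominated. Suppose that, for every map $x:M\to B$ from an affine spectrum and every $t:F\to\Be M$ with $\Be(x)t=0$, there is a map $g:M'\to M$ from an affine spectrum such that $xg=0$ and $t$ factors through $\Be(g)$. Then $B$ is tame. If $g$ can be taken geometric, then $B$ is strictly tame.
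\end{itemize}
\end{lemma}

\begin{proof}
$(1)$ follows by base change.

$(2)$ Let $B'\to B\to B''$ be a cofibre sequence and $x:M\to B$. Cover $\fib(M\to B'')$ by $M_1$. It maps to $B'$, and $\fib(M_1\to B')\to\fib(x)$ is a cover by base change. Now cover $\fib(M_1\to B')$. If $B$ is a retract of $\widetilde B$, then $\fib(x)$ is a retract of $\fib(M\to\widetilde B)$ over $M$.

$(3)$ Take $F=\Be(\fib(x))$, and lift $g$ to $\tilde g:M'\to\fib(x)$. The identity of $F$ is the sum of a map factoring through $\Be(\tilde g)$ and a map factoring through $\Be(\Sigma^{-1}B)$. So we add to $\tilde g$ a cover of $\Sigma^{-1}B$. The map from this cover to $M$ is zero, hence geometric.
\end{proof}

\begin{corollary}\label{spheres}
The spheres $\Sigma^{-i}T^n$, for $i\geq0$ and $n\in\Z$, are strictly tame.
\end{corollary}

\begin{proof}
Their desuspensions are dominated, since $\Sigma^{-1}\one=T^{-1}\wedge\G_m$. Combine Lemma \ref{represent}, Proposition \ref{key} and Lemma \ref{formal}(3).
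\end{proof}

\begin{proposition}\label{tame}
If $N$ is pure and $j\geq0$, then $\Sigma^{-j}N$ is tame.
\end{proposition}

\begin{proof}
By Lemma \ref{formal}(2) we may take $N=\Th(X,\xi)$. First let $X\subset\PP^d$ be projective. By motivic Atiyah duality \cite{Hu}, \cite[\S\S5--6]{Ho}, we have $N^\vee=\Th(X,-\xi-T_X)$, and the coevaluation is the composite
$$
\eta:\one\longrightarrow\Th(\PP^d,-T_{\PP^d})\longrightarrow\Th(X,-T_X)\longrightarrow N\wedge N^\vee.
$$
The first map is dual to $\PP^d_+\to\one$, the second is the Pontryagin--Thom collapse, and the third is the diagonal. Represent these Thom spectra by vector bundles on a Jouanolou device of $\PP^d$ and on its restriction to $X$. Then the last two maps are induced by geometric maps of Thom spaces.

The object $\Th(\PP^d,-T_{\PP^d})$ is a finite extension of spheres $T^n$. The cofibre $C$ of the first map is a retract of it, so $C$ is strictly tame. Take a geometric cover $M_0\to\Th(\PP^d,-T_{\PP^d})$, and then a cover $\Xi\to\fib(M_0\to C)$ by an affine spectrum such that $\Xi\to M_0$ is geometric. By base change we obtain a cover $c:\Xi\to\one$ for which $\eta c$ is geometric.

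Now let $x:M\to\Sigma^{-j}N$ and $t$ be as in Lemma \ref{formal}(3). Let $x':N^\vee\wedge M\to\Sigma^{-j}\one$ be adjoint to $x$. Then $x=(N\wedge x')(\eta\wedge M)$, and $\Be(x')$ annihilates $\Be(N^\vee)\wedge t$. Apply Corollary \ref{spheres} to a geometric cover of $N^\vee\wedge M$. We get a geometric map $g':M'\to N^\vee\wedge M$ such that $x'g'=0$ and $\Be(N^\vee)\wedge t$ factors through $\Be(g')$. Choose a geometric cover $c':M''\to N$, and consider the geometric maps
$$
g_0=\eta c\wedge M:\Xi\wedge M\to N\wedge N^\vee\wedge M,\qquad
g_1=c'\wedge g':M''\wedge M'\to N\wedge N^\vee\wedge M.
$$
Lift $t$ to $t_0:F\to\Be(\Xi\wedge M)$. The map $\Be(g_0)t_0=\Be(\eta)\wedge t$ factors through $\Be(N\wedge N^\vee)\wedge t$, so it equals $\Be(g_1)t_1$ for some $t_1$.

After passing to covers, $g_0$ and $g_1$ are given by geometric maps from smooth affine $U_0$ and $U_1$ to the same Thom space. Use $g_\epsilon$ on $U_\epsilon\times\{\epsilon\}$, and the base point elsewhere, to define a geometric map on $(U_0\sqcup U_1)\times\SSS^0$. Proposition \ref{key} gives maps $e_0,e_1$ from an affine spectrum to the sources of $g_0,g_1$ such that $g_0e_0=g_1e_1$, and such that $(t_0,t_1)$ factors through $\Be(e_0,e_1)$. Put $g=(c\wedge M)e_0$. Then $t$ factors through $\Be(g)$, and
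$$
xg=(N\wedge x')g_0e_0=(N\wedge x')g_1e_1=0.
$$
As $\Sigma^{-j-1}N$ is dominated, Lemma \ref{formal}(3) applies.

A smooth proper $X$ becomes projective after a sequence of blow-ups in smooth centres. Let $X'\to X$ be one of them, with centre $Z$ and exceptional divisor $D$. Write $\Gamma(-)$ for the dual of the Thom spectrum of a virtual bundle pulled back from $X$; this is again a Thom spectrum. There is a fibre sequence $\Gamma(X)\to\Gamma(X')\oplus\Gamma(Z)\to\Gamma(D)$. We conclude by Lemma \ref{formal}(2) and induction on the dimension and on the number of blow-ups.
\end{proof}

\begin{theorem}\label{dominated}
Let $N$ be pure, and let $B$ be a finite extension of objects $\Sigma^{-j}N_j$ with $N_j$ pure and $j\geq0$. Then the fibre of any map $N\to B$ is dominated.
\end{theorem}

\begin{proof}
Since $B$ is tame, it suffices to show that pure objects are dominated. Thom spectra are. Let $N$ be the fibre of $e:N''\to\Sigma N'$, where $N'$ and $N''$ are pure and dominated. By Theorem \ref{HP}(1) and compactness, $e$ vanishes in $\Sigma N'\wedge\Theta$, for some finite stage $\Theta$ of $\MGL$. Here $\Theta$ is a Thom spectrum over a Grassmannian, and the unit $\one\to\Theta$ is the inclusion of an open Schubert cell. Its cofibre $\overline\Theta$ is an extension of spheres $T^n$, hence pure. The map $e$ lifts to $N''\to N'\wedge\overline\Theta$, and therefore
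$$
N\simeq\fib\big(N''\oplus(N'\wedge\Theta)\longrightarrow N'\wedge\overline\Theta\big).
$$
This is dominated by Lemma \ref{formal}(1) and Proposition \ref{tame}.
\end{proof}

\section{Covers by projective varieties}\label{s-proj}

So far the coefficients were integral. We now reduce them modulo $p^m$. The construction below combines two known ideas. Root stacks along a boundary divisor approximate its complement profinitely \cite{CSST}, and linear sections approximate classifying spaces by projective varieties \cite{AH}.

\begin{proposition}\label{hull}
Let $A$ be dominated and $m\geq1$. Then there are a pure object $Y$, a map $h:Y\to A/p^m$, and a map $\sigma:\Be A\to\Be Y$ such that $\Be(h)\sigma$ is the reduction modulo $p^m$.
\end{proposition}

\begin{proof}
We may take $A=U_+$, where $U$ is the complement of a simple normal crossing divisor $D_1\cup\cdots\cup D_r$ in a connected smooth projective $X$. The smooth divisors $D_i$ may be disconnected. We use induction on $r$, the case $r=0$ being trivial. For a variety over $X$, the superscript $\circ$ denotes the part lying outside $D_2\cup\cdots\cup D_r$.

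Let $X'$ be the complement of the zero section in $\cO(-D_1)$. The equation of $D_1$ is a smooth morphism $\phi:X'\to\A^1$, homogeneous of degree one. Fix $d\geq2\dim X$. For a power $q$ of $p$, put
$$
X'_q=\{(x,s)\in X'\times\A^1:s^q=\phi(x)\},\qquad
Z_q=\big(X'_q\times(\A^{d+1}\setminus0)^2\big)/\G_m^2,
$$
where $(\lambda,\mu)$ sends $(x,s,\alpha,\beta)$ to $((\lambda/\mu)^qx,(\lambda/\mu)s,\lambda\alpha,\mu\beta)$. The variety $Z_q$ is smooth and connected, and $D_2\cup\cdots\cup D_r$ pulls back to a simple normal crossing divisor on it. Raising $s$ and the coordinates of $\alpha,\beta$ to the $p$-th power defines transition maps $Z_{pq}\to Z_q$.

Let $Z_q^*\subset Z_q^\circ$ be the open set $s\neq0$. It projects to $U$, compatibly with transitions. This projection has a section $\iota$, given by $\phi(x)=s=1$ and constant $\alpha,\beta$.

\smallskip
\emph{Step 1. For large $q$, the map $(Z_q^*)_+\to U_+\to U_+/p^m$ extends to $(Z_q^\circ)_+$.}
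The obstruction lies in $[C_q,\Sigma U_+/p^m]$, where $C_q=Z_q^\circ/Z_q^*$. We show that the colimit of these groups is zero.

Stratify $\PP^d\times\PP^d$ by the indices $(i,j)$, counted from zero, of the first non-zero coordinates of $\alpha$ and $\beta$. The open sets $i+j\leq\text{const}$ give a finite filtration of $C_q$, preserved by transitions. By excision to the charts $\alpha_i=\beta_j=1$, its graded pieces are sums of the objects
$$
X'^{\circ}_q/(X'^{\circ}_q\setminus\{s=0\})\ \wedge\ T^{i+j}.
$$
The transition acts on the second factor by the $p$-th power of each coordinate.

To identify the first factor, use the variety $\{(x,u,s):us^q=\phi(x)\}\subset X'^\circ\times\A^2$, which is smooth over $\A^2$. Put $W=\phi^{-1}(0)^\circ$. The locus $s=0$ is $W\times\A^1$. The fibres at $u=1$ and $u=0$ are $X'^{\circ}_q$ and $W\times\A^1_s$. By homotopy purity, the inclusions of both fibres induce equivalences on the quotients by $\{s\neq0\}$. They commute with transitions. So the first factor is $W_+\wedge T$, with the $p$-th power map of $T$ as transition.

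Hence the transition on the graded piece is multiplication by $p^{i+j+1}$. Since $U_+/p^m$ is annihilated by $p^{2m}$, the colimit vanishes. Fix such a $q$ and an extension $h_1:(Z_q^\circ)_+\to U_+/p^m$. Then $h_1\iota$ is the reduction map.

\smallskip
\emph{Step 2. A linear section.}
Let $v_q$ denote the Veronese map of degree $q$. The formula $[v_q(\alpha):x\otimes v_q(\beta)]$ defines a morphism from $Z_q$ to a projective bundle over $X$. Let $J$ be the closure of its image. This is the fibrewise join of two Veronese varieties, of dimension $\dim X+2d+1$. The variety $Z_q$ is finite over $J\setminus\partial J$, where $\partial J$ consists of the two ends of the join and has dimension $\dim X+d$.

Embed $J$ in a projective space. A general linear subspace of codimension $\dim X+d+1$ misses $\partial J$, so its preimage $X_1\subset Z_q$ is projective. By Bertini, $X_1$ is smooth of dimension $d$, and $D_2,\ldots,D_r$ pull back to a simple normal crossing divisor on it. The Lefschetz theorem for quasi-finite morphisms from smooth varieties to projective space \cite[Part II, \S1.2]{GM} says that $X_1^\circ(\C)\to Z_q^\circ(\C)$ is $d$-connected. As $d\geq2\dim U$, the section $\iota$ lifts up to homotopy to a continuous map $U(\C)\to X_1^\circ(\C)$.

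Finally, the restriction of $h_1$ to $(X_1^\circ)_+$ extends over $(X_1^\circ)_+/p^{2m}$. Apply the induction hypothesis to $X_1^\circ$ and $2m$, and compose.
\end{proof}

\section{The Main theorem}\label{s-main}

Fix a prime $p$. For $Z\in\cP(\cA)$ and $z\in\pi_0Z(N)$, write $f(z)\in\pi_0(f_!Z)(\Be N)$ for the image of $z$ under the unit of the adjunction. A bar over a map will now denote its reduction modulo the relevant power of $p$.

\begin{proposition}\label{flat}
Let $Z\in\cP(\cA)$ be $p$-torsion.
\begin{itemize}
\item[$(1)$] Every element of $\pi_0(f_!Z)(F)$ has the form $t^*f(z)$, with $N$ pure, $z\in\pi_0Z(N)$ and $t:F\to\Be N$.
\item[$(2)$] If $t^*f(z)=0$, then there is a map $g:N'\to N$ of pure objects such that $g^*z=0$ and $t$ factors through $\Be(g)$.
\end{itemize}
\end{proposition}

\begin{proof}
$(1)$ Call $\Sigma^iy(N)$ a cell of degree $i$. The object $Z$ is a filtered colimit of finite extensions of cells, so our element comes from one of these, say $Z_0$. Since the $y(N)$ are connective, the cells can be attached in order of increasing degree. The quotient by the $0$-skeleton stays $1$-connective under $f_!$. So we may assume that the cells of $Z_0$ have degrees $\leq0$, and that our element comes from $\zeta\in\pi_0(f_!Z_0)(F)$.

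Let $y(N_0)$ be the quotient of $Z_0$ by its $(-1)$-skeleton. The object $|Z_0|$ is dominated by Theorem \ref{dominated}. As $Z$ is $p$-torsion, $Z_0\to Z$ factors through $Z_1=Z_0/p^m$ for some $m$. The cells of $Z_1$ have degrees $\leq1$, and the top one is $\Sigma y(N_0)$.

For pure $Y$, the cofibre of $Z_1(Y)\to\op{map}(Y,|Z_1|)$ is an extension of spectra $\Sigma^i\tau_{<0}\op{map}(Y,N)$, one for each cell $\Sigma^iy(N)$. This gives an exact sequence
\begin{equation}\label{exact}
0\longrightarrow\pi_0Z_1(Y)\longrightarrow[Y,|Z_1|]\longrightarrow[Y,\Sigma N_0].
\end{equation}
In the same way, $\pi_0(f_!Z_1)(F)\to[F,\Be|Z_1|]$ is injective.

Take $h:Y\to|Z_1|$ and $\sigma:\Be|Z_0|\to\Be Y$ from Proposition \ref{hull}. Let $N$ be the fibre of the composite $Y\to|Z_1|\to\Sigma|Z_0|\to\Sigma N_0$. It is an extension of $Y$ by $N_0$, hence pure. Since $\Be(h)\sigma$ is the reduction, $\sigma$ lifts to $\sigma':\Be|Z_0|\to\Be N$. By (\ref{exact}), the map $N\to|Z_1|$ comes from some $z\in\pi_0Z_1(N)$. Put $t=\sigma'\circ|\zeta|$. Then $t^*f(z)$ and the reduction of $\zeta$ have the same image in $[F,\Be|Z_1|]$, so they are equal.

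$(2)$ Extend $z$ to a map $y(N)/p^m\to Z$, with fibre $Z'$. The class of $t$ in
$$
\pi_0(y(\Be N)/p^m)(F)=[F,\Be N]/p^m
$$
lifts to $\pi_0(f_!Z')(F)$. By $(1)$, the lift is $t'^*f(z')$ for some $z'\in\pi_0Z'(N'')$. Represent the image of $z'$ in $[N'',N]/p^m$ by a map $g'$. Then $g'^*z=0$ and $t\equiv\Be(g')t'\pmod{p^m}$. Take $g=(g',p^m):N''\oplus N\to N$.
\end{proof}

Part $(2)$ makes topological relations algebraic. The next statement does the same for topological maps.

\begin{proposition}\label{algebraise}
Let $N_0,N_1$ be pure. Suppose that $\rho:\Be N_1\to\Be N_0/p^m$ and $t_\epsilon:F\to\Be N_\epsilon$, $\epsilon=0,1$, satisfy $\rho t_1=\bar t_0$. Then there are a pure $N$, maps $g_\epsilon:N\to N_\epsilon$ and a map $t:F\to\Be N$ such that
$$
\Be(g_\epsilon)t=t_\epsilon\qquad\text{and}\qquad\rho\Be(g_1)=\overline{\Be(g_0)}.
$$
\end{proposition}

\begin{proof}
Put $M=N_1\oplus N_0$ and $Z=\Sigma^{-2w}y(T^w\wedge N_0)/p^m$, where $w\geq1$ is so large that $M^\vee\wedge T^w\wedge N_0$ is effective. Since $w\geq1$, the connective covers do not affect $\pi_0$, and
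$$
\pi_0Z(M)=[M,\Sigma^{-2w}T^w\wedge N_0/p^m],\qquad
\pi_0(f_!Z)(-)=[-,\Be N_0/p^m].
$$
By Theorem \ref{Levine}, there is $z\in\pi_0Z(M)$ with $f(z)=(\rho,-\overline{\id})$. Apply Proposition \ref{flat}(2) to $z$ and $(t_1,t_0)$.
\end{proof}

\begin{proposition}\label{dense}
For every finite spectrum $F$ and every $m$, there are a pure $N$ and maps $t:F\to\Be N$ and $s:\Be N\to F$ with $st\equiv\id\pmod{p^m}$.
\end{proposition}

\begin{proof}
Rationally $F$ is a sum of spheres. Every sphere is a summand of $\Be(T^w\wedge C_+)$, for an elliptic curve $C$ and some $w$. So there are a pure $N_0$ and maps $i:F\to\Be N_0$ and $r:\Be N_0\to F$ with $ri=l\cdot\id$, for a non-zero integer $l$. Let $p^a$ be the $p$-part of $l$, and put $n=m+a$.

Consider $Z=F\otimes\Sigma^{-2w}y(T^w)/p^n$, using the action of spectra on $\cP(\cA)$. For $w\gg0$ we have $\pi_0(f_!Z)(-)=[-,F/p^n]$. Proposition \ref{flat}(1) gives a pure $N_1$ and maps $t_1:F\to\Be N_1$ and $\rho:\Be N_1\to F/p^n$ with $\rho t_1=\overline{\id}$. Apply Proposition \ref{algebraise} to $(i/p^n)\rho$, $t_1$ and $t_0=i$, obtaining $N$, $g_\epsilon$ and $t$.

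Let $\beta:\Be N\to\Sigma F$ be the Bockstein of $\rho\Be(g_1)$. Since $(i/p^n)\rho\Be(g_1)$ has an integral lift, $(\Sigma i)\beta=0$, and so $l\beta=0$. Also $p^n\beta=0$. Hence $p^a\beta=0$. But $p^a\beta$ is the Bockstein of the further reduction of $\rho\Be(g_1)$ to $F/p^m$. That reduction therefore lifts to a map $s:\Be N\to F$, and $st\equiv\id\pmod{p^m}$.
\end{proof}

\begin{theorem}\label{presheaves}
The counit $f_!f^*X\to X$ is an equivalence for every torsion $X\in\cP(\cB)$.
\end{theorem}

\begin{proof}
We may assume that $X$ is $p$-torsion. By shifting, it suffices to consider $\pi_0$ of the values at a finite spectrum $F$. By Proposition \ref{flat}(1), the elements of $\pi_0(f_!f^*X)(F)$ have the form $t^*f(z)$, with $z\in\pi_0X(\Be N)$. The counit sends such an element to $t^*z$.

Let $\xi\in\pi_0X(F)$ be annihilated by $p^m$. With $t$ and $s$ as in Proposition \ref{dense}, we have $\xi=t^*(s^*\xi)$. This proves surjectivity.

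Suppose that $t^*z=0$, and choose $m$ with $p^mz=0$. Take $t':F\to\Be N'$ and $s:\Be N'\to F$ from Proposition \ref{dense}. Apply Proposition \ref{algebraise} to $\rho=\overline{ts}$ and the pair $(t',t)$. We get maps $g':N''\to N'$, $g:N''\to N$ and $t'':F\to\Be N''$ with
$$
\Be(g)t''=t\qquad\text{and}\qquad\Be(g)\equiv ts\Be(g')\pmod{p^m}.
$$
The congruence gives $g^*z=0$. Therefore $t^*f(z)=t''^*f(g^*z)=0$.
\end{proof}

\begin{proof}[Proof of parts $(1)$ and $(2)$ of Theorem \ref{main}]
Write $R=R_E$ and $G=G_E$. For torsion $X\in\Syn(E)$, Theorem \ref{presheaves} gives $RG(X)=L_Ef_!f^*X\simeq X$. This is $(1)$.

Let $C$ be the fibre of $\one\to G(\one)$, let $C'=\fib(C\to C\otimes\Q)$, and define
$$
\Upsilon_E=\cofib(C'\to\one).
$$
For torsion $A\in\SH(k)$, the projection formula gives
\begin{equation}\label{proj}
\Upsilon_E\wedge A\simeq G(\one)\wedge A\simeq GR(A).
\end{equation}
By $(1)$, the map $R(A)\to RGR(A)$ is an equivalence, so $R(C\wedge A)=0$. Taking $A=\fib(\one\to\one\otimes\Q)$ we get $R(C')=0$. As $C'$ is torsion, (\ref{proj}) gives $\Upsilon_E\wedge C'=0$.

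Thus $\one\to\Upsilon_E$ is a $\wedge$-projector, and $R$ factors through $\Upsilon_E\wedge\SH(k)$. By $(1)$ and (\ref{proj}), $R$ and $G$ are inverse equivalences between the $p$-torsion objects of this category and those of $\Syn(E)$. On both sides, completion identifies $p$-torsion objects with $p$-complete ones. This is $(2)$.
\end{proof}

In particular, the bigraded homotopy groups of the projector are synthetic homotopy groups:
$$
[\Sigma^jT^w,\Upsilon_E/n]\cong[\Sigma^j\nu S^{2w},\one/n]_{\Syn(E)}.
$$

\begin{corollary}\label{cycles}
Let $X$ be smooth and projective over $k$, and $m\geq1$. There are a smooth projective $Y$, possibly disconnected, and an algebraic cobordism correspondence $\gamma\in\Omega^*(Y\times X)$ with the following properties. The map $\gamma^*:\MU^*(X(\C))\to\MU^*(Y(\C))$ is split injective, and it sends every class of even degree to the sum of an algebraic class and a multiple of $p^m$.
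\end{corollary}

\begin{proof}
The module $\MU^{2*}(X(\C))$ is finitely generated over the Lazard ring. Its generators together define a map $u:\Be X_+\to\Be N_0$, where $N_0$ is a sum of $T$-twists of finite stages of $\MGL$. Apply Proposition \ref{algebraise} with $N_1=X_+$, $\rho=\bar u$, $t_1=\id$ and $t_0=u$. Then $g_1:N\to X_+$ is a cover, and the pull-backs of the generators are congruent to the classes defined by $g_0$. By Theorem \ref{HP}(1), the module $\MGL\wedge N$ is a summand of a sum of Tate twists of motives of smooth projective varieties. Finally, $\MGL^{2*,*}=\Omega^*$ by \cite{Le2}.
\end{proof}

\begin{corollary}\label{steenrod}
Every additive natural transformation $\op H^i(\Be(-);\F_p)\to\op H^j(\Be(-);\F_p)$ on pure motivic spectra is given by a unique Steenrod operation.
\end{corollary}

\begin{proof}
Apply Theorem \ref{presheaves} to the discrete presheaves $\op H^i(-;\F_p)$ on $\cB$. Maps between these presheaves are the Steenrod operations.
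\end{proof}

\begin{remark}\label{rational}
The presheaf $\op H^1(-;\Q)$ belongs to $\Syn(\MU)$ and has only scalar endomorphisms. Its restriction to pure objects carries an action of the motivic Galois group, which acts on $\op H^1$ of an elliptic curve through its Mumford--Tate group. So the torsion hypothesis in Theorem \ref{main}(1) cannot be dropped.
\end{remark}

\section{Synthetic points}\label{s-points}

It remains to prove part $(3)$ of the Main Theorem. We keep the notation $R=R_E$ and $G=G_E$.

\begin{lemma}\label{stable}
For every compact $p$-torsion $X\in\Syn(E)$, there are compact $p$-torsion $A,B\in\SH(k)$ with $R(A)\simeq R(B)\oplus X\oplus\Sigma X$.
\end{lemma}

\begin{proof}
Write $G(X)$ as a filtered colimit of compact $p$-torsion objects $A_i$. Then $X=\op{colim}R(A_i)$, by part $(1)$ of the Main Theorem. By compactness, some $R(A_i)\to X$ has a section, so $R(A_i)=X\oplus X'$. The compact object $X'$ maps to zero in the colimit, hence in some $R(A_j)$. Then $R(A_j)=X\oplus X''$, and the transition map is $\id_X\oplus0$. For $B=\cofib(A_i\to A_j)$ we get $R(B)=\Sigma X'\oplus X''$. Take $A=\Sigma A_i\oplus A_j$.
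\end{proof}

If $B$ is compact and $p$-torsion, every idempotent $e\in\Z_p[S_n]$ defines a summand $eB^{\wedge n}$, and this construction commutes with $R$. The use of such summands to cut down supports goes back to J.~Smith \cite{HS}.

\begin{lemma}\label{schur}
For every compact $p$-torsion $B\in\SH(k)$, there is a non-zero idempotent $e\in\Z_p[S_n]$, for some $n$, with $eR(B)^{\wedge n}=0$.
\end{lemma}

\begin{proof}
The object $R(B)$ is a retract of $L_EZ$, where $Z\in\cP(\cB)$ has a finite filtration with graded pieces $\Sigma^iy(F_i)$. Let $V=\bigoplus_i\Sigma^i\op H_*(F_i;\F_p)$, viewed as a super vector space, and lift it to a free super $\Z_{(p)}$-module $\widetilde V$.

All hook lengths of the partition $((p-1)l,(p-1)(l-1),\ldots,p-1)$ are prime to $p$. So its normalised Young symmetriser $e$ lies in $\Z_{(p)}[S_n]$. For large $l$ the partition contains any given rectangle, and then $e$ annihilates $(\widetilde V\otimes\Q)^{\otimes n}$ \cite{BR}. Hence it annihilates $\widetilde V^{\otimes n}$ and $V^{\otimes n}$.

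A summand of a finite $p$-local spectrum with trivial mod $p$ homology is zero. So $e$ annihilates $(\bigoplus_i\Sigma^iy(F_i))^{\wedge n}_{(p)}$. This is the associated graded of a finite $S_n$-equivariant filtration of $Z^{\wedge n}_{(p)}$. Therefore $eZ^{\wedge n}_{(p)}=0$.
\end{proof}

\begin{proposition}\label{injective}
Distinct primes of positive characteristic of $\Syn(E)^c$ have distinct preimages in $\SH^c(k)$.
\end{proposition}

\begin{proof}
Suppose that $\mathfrak p$ and $\mathfrak q$ have the same preimage, and let $X\in\mathfrak p\setminus\mathfrak q$. Both primes have the same characteristic $p$. Replacing $X$ by $X/p$, we may assume that it is $p$-torsion. Take $A$ and $B$ from Lemma \ref{stable}.

By Lemma \ref{schur}, there is a least $n\geq1$ for which some non-zero idempotent $e\in\Z_p[S_n]$ satisfies $eR(B)^{\wedge n}\in\mathfrak q$. The object $eR(A)^{\wedge n}$ has the summand
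$$
e\Z_p[S_n]\otimes_{\Z_p[S_{n-1}]}\big(R(B)^{\wedge(n-1)}\wedge X\big).
$$
As a right $\Z_p[S_{n-1}]$-module, $e\Z_p[S_n]$ is non-zero and projective. So it has a summand $e'\Z_p[S_{n-1}]$ for a non-zero idempotent $e'$. Thus $eR(A)^{\wedge n}$ has the summand $e'R(B)^{\wedge(n-1)}\wedge X$. By the minimality of $n$, and since $\mathfrak q$ is prime, this summand is not in $\mathfrak q$. Hence $eR(A)^{\wedge n}\notin\mathfrak q$.

On the other hand, $R(eB^{\wedge n})$ lies in $\mathfrak q$, and so in $\mathfrak p$. Modulo $\mathfrak p$ the objects $R(A)$ and $R(B)$ are isomorphic. So $R(eA^{\wedge n})$ lies in $\mathfrak p$, and hence in $\mathfrak q$. This is a contradiction.
\end{proof}

We call these preimages \emph{synthetic points}. The next statement completes the proof of the Main Theorem.

\begin{proposition}
No synthetic point is isotropic.
\end{proposition}

\begin{proof}
The isotropic points of characteristic $p$ are the $\mathfrak a_{(p,m),k}$. We exhibit an object which lies in all of them, and in no synthetic point of characteristic $p$.

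Let $C$ be an elliptic curve without complex multiplication. Since $C_+^\vee\simeq T^{-1}\wedge C_+$, the origin and the structure map split off both $\one$ and, dually, $T$. As $[\one,T]=0$, we get $C_+\simeq\one\oplus J\oplus T$, with $J$ pure and $\Be J\simeq S^1\oplus S^1$. Let $e\in\Z_{(p)}[S_{p-1}]$ be the sign idempotent, and put $N=e(J^{\wedge(p-1)}/p)$. On homology, $e$ cuts out $\op{Sym}^{p-1}\op H_1(C)$, which has rank $p$. So $R(N)$ is a sum of $p$ copies of $\nu S^{p-1}/p$, and $N$ lies in no synthetic point of characteristic $p$.

By \cite[Proposition 7.4]{DV}, an object lies in $\mathfrak a_{(p,m),k}$ if its weight complex of numerical $K(p,m)$-motives over the flexible closure of $k$ vanishes. So it suffices to show that every endomorphism, of any degree, of the $p$-local cobordism motive $eJ^{\wedge(p-1)}$ over that field has trace divisible by $p$.

Such an endomorphism is defined over a finitely generated field, which we embed in $\C$. Rationally it is a combination of Chow correspondences with coefficients in the Lazard ring. These act by scalars on the absolutely simple Hodge structure $\op{Sym}^{p-1}\op H_1(C;\Q)$. Thus the endomorphism acts by a scalar on the $\MU$-homology of our motive. This homology is free of rank $p$, so the trace is divisible by $p$.
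\end{proof}

\begin{example}
Let $h$ be an additive tensor functor from finite spectra to graded vector spaces over a field of characteristic $p$, which sends $\MU$-split cofibre sequences to short exact sequences. It extends to a tensor functor from $\Syn(\MU)^c$ to complexes of graded vector spaces, and so defines a synthetic point.

The functor $h$ need not be a homology theory. For example, take $h_i(F)=\op H(\op H_*(F;\F_p);Q_i)$, the Margolis homology of the Milnor operation $Q_i$. It satisfies the condition because $Q_i$ acts trivially on $\op H_*(\MU;\F_p)$. Mitchell's complexes \cite{Mi} of type $n$ are annihilated by $h_i$ exactly when $i<n$. By Proposition \ref{injective}, the functors $h_0,h_1,\ldots$ define pairwise distinct points of $\Spc(\SH^c(k))$. They are not isotropic. They do not come from the Betti realisation either, since they do not invert $\tau:\Sigma^2T^{-1}/p\to\one/p$, whose source and target are sent to different degrees.
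\end{example}

\end{document}
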